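\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\lis}{\mathrm{LIS}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\df}{\mathrm{defect}}
\newcommand{\IP}{\mathrm{IP}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}

\title{An almost polynomial space lower bound for randomized streaming approximation of the longest increasing subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

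\begin{abstract}
The length of the longest increasing subsequence (LIS) of a stream of $n$ numbers can be approximated within $1+\eps$ in $\widetilde O(\sqrt n)$ space, and deterministic algorithms cannot do better. For randomized algorithms, the best lower bound has been $\Omega(\log n)$ since 2007. This has left open whether polylogarithmic space suffices, as it does for the distance to monotonicity.

We show that it does not. Every randomized one-pass algorithm that approximates the LIS length within any constant factor needs $n^{\Omega(1/(\log\log n)^6)}$ bits of space. Even a factor of $2^{(\log n)^{1-\delta}}$ requires $2^{(\log n)^{\delta-o(1)}}$ bits. The bounds allow two-sided error, and the input is fixed before the algorithm draws its random bits. They also hold for the longest common subsequence in the asymmetric streaming model, even if the fixed string has no repeated symbol.

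The proof has two parts. A recursive construction gives a lower bound for a small gap. A general amplification procedure for the streaming LIS problem then enlarges the gap with no loss in the space bound.
\end{abstract}

\section{Introduction}

For a sequence $x=(x(1),\ldots,x(n))$ of numbers, $\lis(x)$ denotes the largest $k$ for which there are indices $i_1<\cdots<i_k$ with $x(i_1)<\cdots<x(i_k)$. The complementary quantity $n-\lis(x)$ is the \emph{distance to monotonicity}. Both measure how close $x$ is to being sorted. In the streaming model an algorithm reads $x$ once, from left to right, and is charged for the memory it keeps. Computing either quantity exactly takes linear space \cite{GJKK07,SW07}, so the interest is in approximation.

For the distance to monotonicity, very little space is enough. Saks and Seshadhri \cite{SS13} obtained a $(1+\eps)$-approximation in space $O(\eps^{-1}\log^2n)$ by running the usual dynamic program and forgetting its entries at random. This estimates $\lis(x)$ up to an additive $\eps n$, which says nothing when the LIS is short. For a multiplicative $(1+\eps)$-approximation of $\lis(x)$, the deterministic space complexity is $\widetilde\Theta(\sqrt n)$ \cite{GJKK07,GG07,EJ08}.

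The randomized complexity of a constant factor approximation is singled out in \cite{SS13} as a major open problem. As recently as \cite{GKSY26}, nothing better than $\Omega(\log n)$ was known on the lower bound side. In particular, it was possible that a cleverer use of randomness would approximate the LIS in polylogarithmic space.

\subsection{Results}

We rule this out. Say that an algorithm \emph{$\alpha$-approximates} the LIS if, on every input $x$, its output lies in $[\lis(x)/\alpha,\ \alpha\,\lis(x)]$ with probability at least $2/3$. Space is measured in bits, in the worst case. The algorithm may be nonuniform, and it is not charged for storing random bits. We write $\log$ for the base $2$ logarithm.

\begin{theorem}\label{thm:lis}
Fix $\delta\in(0,1)$. Let $n$ be sufficiently large and let $2\le\alpha\le2^{(\log n)^{1-\delta}}$. Every randomized one-pass algorithm that $\alpha$-approximates the LIS of a sequence of $n$ distinct integers from $[2n]$ uses at least
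\[
n^{1/(\log\alpha\,\cdot\,(\log\log n)^6)}
\]
bits of space.
\end{theorem}

For constant or polylogarithmic $\alpha$, and so also for $(1+\eps)$-approximation, the bound is $2^{(\log n)^{1-o(1)}}$. It is superpolylogarithmic throughout the stated range of $\alpha$.

Saks and Seshadhri also studied the longest common subsequence (LCS) in the \emph{asymmetric} model, where $x$ is streamed and a second string $y$ can be read freely. If no symbol repeats in $y$, their algorithm achieves additive error $\eps n$ in polylogarithmic space. That guarantee cannot be made multiplicative.

\begin{corollary}\label{cor:lcs}
The bound of Theorem~\ref{thm:lis} holds for $\alpha$-approximating the LCS of two strings of length $2n$ in the asymmetric model, even when all symbols of $y$ are distinct.
\end{corollary}

These results do not determine the randomized complexity completely. We do not prove a bound of $n^{\Omega(1)}$, and our argument is limited to one pass.

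\subsection{Techniques}

The deterministic lower bounds run many candidate subsequences side by side and ask whether one of them is long. The resulting communication problems are easy for randomized protocols \cite{Cha12}. The difficulty is that a long subsequence leaves evidence in many places, and an algorithm has to catch only a little of it.

We also use parallel candidates, which we call \emph{tracks}, but we nest them in a deep tree. The leaves of the tree hold bits. In a yes-instance, a hidden set of \emph{planted} leaves all hold $1$, and together they form a long increasing subsequence. Each bit is encoded so that an algorithm with $s$ bits of memory can, in effect, look at only a limited number of the leaves that are passing at the same time. We then compare two quantities.

The first is the number of planted leaves that the algorithm \emph{needs} to see. Once every $D$ levels, we turn each subtree into a yes-instance with a small probability $\eta$. These decoys barely lengthen the LIS. Because of them, a subtree can contribute at most $\ln(1/\eta)$ nats of evidence that it is planted. Over $D$ levels, however, the planted subtrees are hidden among $2^D$ times as many others, so $\Omega(D)$ nats are needed. When $D$ is a large multiple of $\ln(1/\eta)$, the required number of planted leaves grows by a large constant factor every $D$ levels.

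The second is the number of planted leaves that the algorithm \emph{can} see. At a planted node all tracks but one are yes-instances, and only after they have passed does the stream reveal which tracks are usable. Thus nothing the algorithm has seen helps it to aim. We make the number of parallel tracks almost equal to the number of consecutive subtrees in a track. The number of planted leaves seen then grows by a smaller constant factor every $D$ levels. After $DL$ levels the two quantities differ by $2^{\Omega(L)}$, which gives the space bound.

To keep an increasing subsequence from switching tracks, we offset the tracks and equalize them with staircases at both ends. Ordinary staircases at every level would dilute the gap between yes- and no-instances. We therefore build the staircases out of recursive instances too. The relative gap that remains is $1/\mathrm{polylog}(L)$.

Finally, we enlarge the gap. Substituting one sequence into every element of another multiplies LIS lengths, but a hybrid argument over all the copies needs the distinguishing advantage to be extremely small. We give a simple construction that roughly squares the advantage and nearly preserves the gap. A few rounds of it make the substitution safe.

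\subsection{Previous work}

Liben-Nowell, Vee and Zhu \cite{LVZ05} first considered LIS and LCS in data streams. Gopalan, Jayram, Krauthgamer and Kumar \cite{GJKK07} gave the $\widetilde O(\sqrt n)$-space approximation. The matching deterministic lower bound is due to G\'al and Gopalan \cite{GG07} and to Ergun and Jowhari \cite{EJ08}, and Chakrabarti \cite{Cha12} showed that their approach fails under randomization. The logarithmic randomized bound is due to Sun and Woodruff \cite{SW07}. The closest recent result is by G\'al, Kol, Saxena and Yu \cite{GKSY26}. They extend the $\sqrt n$ bound to the white-box model, in which the stream is chosen by an adversary who sees the algorithm's internal state. Li and Zheng prove lower bounds for the asymmetric model \cite{LZ21} and for other reading orders \cite{LZ23}. Naumovitz and Saks \cite{NS15} give a deterministic polylogarithmic space algorithm for the distance to monotonicity.

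Several of our ingredients come from elsewhere. We pass from space to queries using the lifting theorem of Chattopadhyay, Filmus, Koroth, Meir and Pitassi \cite{CFKMP21}, which builds on \cite{GPW17}. This is the only substantial result we use without proof. Revealing the relevant part of an input after it has passed is the idea behind the one-way lower bound for indexing. The logarithmic cost of coping with noise or error in many copies of a problem appears in \cite{FRPU94,BB19,BGKW20}, and Ben-David and Blais \cite{BB20} use squared Hellinger distance as a measure of progress in composition theorems. Our reduction of the advantage is in the spirit of the streaming XOR lemma of Assadi and N \cite{AN21}, with XOR replaced by an operation that preserves an LIS gap. Multiscale hard instances have been used for query lower bounds on edit distance \cite{AKO10} and on nonadaptive LIS estimation \cite{NV21}.

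\section{Chains in templates}

All our inputs are subsequences of a fixed permutation. It is convenient to describe that permutation by two orders.

\subsection{Templates and rankings}

A \emph{template} $T$ is a finite set of \emph{points} with two linear orders, called \emph{time} and \emph{value}. We write $p\prec q$ if $p$ precedes $q$ in both. An \emph{instance} is a subset $X\subseteq T$, and $\lis(X)$ is the size of its largest $\prec$-chain.

A \emph{ranking of length $w$} is a map $\rk:T\to[w]$ such that $p\prec q$ implies $\rk(p)<\rk(q)$. It has \emph{width} $h$, for a positive integer $h$, if $\rk(p)-\rk(q)<h$ whenever $p$ precedes $q$ in at least one of the two orders. Every ranking of length $w$ has width $w$. In a ranked template we put
\[
\df(X)=1-\lis(X)/w\in[0,1].
\]
We use four operations.
\begin{itemize}
\item The \emph{sum} of a list of templates places each after the previous one in both orders. LIS values add. Ranks are shifted so that lengths add, and the sum has the largest of the widths.
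\item The \emph{skew sum} places each template after the previous one in time and before it in value. Its LIS is the maximum over the parts.
\item The \emph{product} $T\otimes T'$ is the set $T\times T'$ with both orders lexicographic. It has the ranking $(\rk(p)-1)w'+\rk(p')$, of length $ww'$. Given $X\subseteq T$ and $X_p\subseteq T'$ for $p\in T$, the \emph{product instance} is $\{(p,p'):p\in X,\ p'\in X_p\}$. Its LIS lies between $\lis(X)\min_p\lis(X_p)$ and $\lis(X)\max_p\lis(X_p)$.
\item The \emph{$A$-fold blow-up} replaces every point by a chain of $A$ points, consecutive in both orders. It multiplies length and width by $A$. Blowing up an instance preserves its defect.
\end{itemize}

\subsection{Streaming programs and the main technical result}

An \emph{$s$-program} on $T$ is a deterministic machine with $2^s$ states. It visits the points in time order. At each point it learns whether that point is in $X$, and updates its state by a rule that may depend on the point. Its \emph{advantage} on two distributions of instances is the total variation distance between the two resulting laws of its final state.

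\begin{definition}
Distributions $\cY,\cN$ on the instances of a template form a \emph{$(\gamma,s,\beta)$-hard pair} if, for some integer $w\ge2$:
\begin{itemize}
\item $\lis(X)=w$ on the support of $\cY$;
\item $\lis(X)\le(1-\gamma)w$ on the support of $\cN$;
\item every $s$-program has advantage at most $\beta$.
\end{itemize}
The \emph{size} of the pair is the number of points of the template.
\end{definition}

\begin{theorem}\label{thm:main}
For every sufficiently large integer $L$ there is a $(\gamma,\lfloor e^{L/2}\rfloor,L^{-1/2})$-hard pair of size $2^{O(L\log L\log\log L)}$ with $\gamma=\Theta(1/\log^4L)$.
\end{theorem}

Sections~\ref{sec:construction} and~\ref{sec:analysis} prove this theorem. Section~\ref{sec:app} derives the results of the introduction from its statement alone.

\section{The hard distributions}\label{sec:construction}

Throughout, $L$ is sufficiently large and $s=\lfloor e^{L/2}\rfloor$. The tree has parameters
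\[
D=\lceil10^6\ln L\rceil,\qquad K=D-2,\qquad A=4D^2,\qquad \ell=DL,\qquad \eta=L^{-4},\qquad \gamma_0=\frac1{5D^4}.
\]
With $c$ the absolute constant of Theorem~\ref{thm:lift} below, the leaves have parameters
\[
W=D^{3\ell},\qquad b=\lceil4c\log W\rceil,\qquad r=\lfloor L/(12\ln b)\rfloor .
\]
Then $b=\Theta(LD\log D)$ and $r=\Theta(L/D)$, and $2Ab^{3r}\le e^{L/2}$. We call a ranked template \emph{thin} if it has length $w$ and width $h$ with $Ah\le(1-1/D)w$.

\subsection{Encoding a bit}

For $\bx,\by\in\{0,1\}^b$, let $\IP(\bx,\by)=\sum_j\bx_j\by_j\bmod2$. The following gadget is built in Appendix~\ref{app:gadget}.

\begin{lemma}\label{lem:gadget}
There are a ranked template $G$ of length $8b$ with at most $44b^2$ points, and instances $X(\bx,\by)\subseteq G$, such that $\lis(X(\bx,\by))=8b$ if and only if $\IP(\bx,\by)=1$. The presence of each point depends only on $\bx$ or only on $\by$.
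\end{lemma}

Let $G^0$ be a single point and $G^j=G\otimes G^{j-1}$. We define a random \emph{encoding} of a bit $z$ in $G^j$. For $j=0$ it is the single point. For $j\ge1$, draw $(\bx,\by)$ uniformly from $\IP^{-1}(z)$, and take the product instance of $X(\bx,\by)$ with independent encodings of $z$ in $G^{j-1}$.

The \emph{leaf template} $T_0$ is the sum of $2A$ copies of $G^r$. It has length $2A(8b)^r$ and width $(8b)^r$, so it is thin. We encode $z$ in $T_0$ by encoding it independently in every copy. An encoding of $1$ has defect $0$. An encoding of $0$ has defect at least
\begin{equation}\label{eq:leafgap}
1-\Bigl(1-\frac1{8b}\Bigr)^r\ \ge\ \frac r{16b}\ =\ \Omega\Bigl(\frac1{D^2\log D}\Bigr),
\end{equation}
which exceeds $\gamma_0$.

\subsection{Parallel tracks}

Let $T$ be thin, with length $w$ and width $h$. Let $B$ be the sum of $D$ copies of the $A$-fold blow-up of $T$, called \emph{main parts}, followed by one copy of $T$, called the \emph{gate}. Then $B$ has length $t=(AD+1)w$ and width $g=Ah\le w-w/D$. For $p\in B$, let $\nu(p)$ be the largest rank among $p$ and the points preceding it in value. This function is nondecreasing in the value order, and $\rk(p)\le\nu(p)<\rk(p)+g$.

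We form a new template $T^+$ from the following pieces: $K$ copies of $B$, called \emph{tracks} $0,\ldots,K-1$, and copies $E_1,\ldots,E_{K-1}$ and $F_1,\ldots,F_{K-1}$ of $T$, called \emph{entry steps} and \emph{exit steps}. Steps and gates together are the \emph{side parts}.

In time, $E_1,\ldots,E_{K-1}$ come first, one after another. The tracks follow in lockstep: for each point of $B$ in time order, we list its $K$ copies. Then come $F_1,\ldots,F_{K-1}$. A point $p$ with rank $\rk(p)$ in its own piece receives a new rank and a key:
\[
\begin{array}{l|l|l}
\text{piece}&\text{new rank }\rk^+(p)&\text{key}\\\hline
E_i&(i-1)w+\rk(p)&2iw\\
\text{track }a&aw+\rk(p)&2aw+\nu(p)\\
F_i&t+(i-1)w+\rk(p)&t+2(i-1)w+\tfrac12
\end{array}
\]
The value order sorts by key. Ties are broken by a fixed order on the pieces, and then by the value order within a piece. Each piece thus keeps both of its original orders.

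\emph{Route $a$} consists of $E_1,\ldots,E_a$, track $a$, and $F_{a+1},\ldots,F_{K-1}$. It has $D$ main parts and $K$ side parts, and these follow one another in both orders. Give a main part weight $A/(AD+K)$ and a side part weight $1/(AD+K)$. For $X\subseteq T^+$, let $\df_a(X)$ be the weighted average of the defects of $X$ in the parts of route $a$.

\begin{lemma}\label{lem:join}
The map $\rk^+$ is a ranking of length $w^+=(AD+K)w$ under which $T^+$ is thin. Every $X\subseteq T^+$ satisfies
\[
\min\{\gamma_0,\ \min_a\df_a(X)\}\ \le\ \df(X)\ \le\ \min_a\df_a(X).
\]
\end{lemma}

\begin{proof}
Call a pair $p\prec q$ a \emph{jump} if it is of one of the five kinds below. In each case we check that $\rk^+(q)-\rk^+(p)>w-g$.
\begin{itemize}
\item \emph{Track $a$ to track $a'>a$.} The time order gives $\rk(q)>\rk(p)-g$, so the difference exceeds $(a'-a)w-g$.
\item \emph{Track $a$ to track $a'<a$.} The keys give $\rk(q)+g>\rk(p)+2(a-a')w$, so the difference exceeds $(a-a')w-g$.
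\item \emph{$E_i$ to track $a<i$.} The keys give $\rk(q)>2(i-a)w-g$. Hence $\rk^+(q)>(i+1)w-g$, while $\rk^+(p)\le iw$.
\item \emph{Track $a$ to $F_i$ with $i\le a$.} The keys give $\rk(p)\le t+2(i-1-a)w$. Hence $\rk^+(p)\le t+(i-2)w$, while $\rk^+(q)>t+(i-1)w$.
\item \emph{An entry step to an exit step.} The difference exceeds $t-(K-1)w\ge w$.
\end{itemize}
Every other pair $p\prec q$ lies on a common route, where $\rk^+$ is the ranking of a sum. So $\rk^+$ is a ranking.

If $p$ precedes $q$ in time, then $\rk^+(p)-\rk^+(q)<(K-1)w+g\le Kw$. For the value order, the table shows that key minus new rank always lies in $(-w,Kw)$. So $\rk^+$ has width $(K+1)w$. Since $A(K+1)w=A(D-1)w\le(1-1/D)w^+$, the template is thin.

The longest chain of $X$ within route $a$ has size $(1-\df_a(X))w^+$, which gives the upper bound. A chain with no jump lies within one route. A chain with a jump has a jump between consecutive points, since otherwise it would also lie within one route and never pass directly from entry to exit; the only remaining possibility is that it runs from entry to exit through a single track, and then it lies within that track's route. So any chain that is not contained in a route misses at least $w-g\ge w/D\ge\gamma_0w^+$ ranks. This gives the lower bound.
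\end{proof}

\subsection{The random tree}

Put $T_{d+1}=T_d^+$. Our template is $T_\ell$. Its size is at most $e^{L/2}(5D^4)^\ell=2^{O(L\log L\log\log L)}$.

The recursion defines a tree of depth $\ell$. Every internal node has $KD$ \emph{main children} and $3K-2$ \emph{side children}, one for each part, so there are at most $W$ leaves. Let $\sigma(v)$ be the number of side children on the path from the root to $v$, including $v$ itself. A leaf $v$ is \emph{informative} if $\sigma(v)\le L/D$.

Given a \emph{type} in $\{0,1\}$ for the root, we generate an instance as follows.
\begin{enumerate}
\item Each internal node $u$ independently draws a uniform ordered pair $(a_u,a'_u)$ of distinct tracks. These two tracks are \emph{live} and the others are \emph{dead}.
\item Types are assigned from the top down. The side children of $u$, and its main children on track $a_u$, are handed the type of $u$. Its main children on track $a'_u$ are handed $0$. Its main children on dead tracks are handed $1$.
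\item A node takes the type it is handed, with one exception. Each node at depth $D,2D,\ldots,LD$ is independently \emph{promoted} with probability $\eta$, and then takes type $1$.
\item Each leaf $v$ receives an independent encoding in $T_0$ of a bit $z_v$. This bit is the type of $v$ if $v$ is informative, and $1$ otherwise.
\item The instance $X_u$ of an internal node is assembled from the instances of its children, blown up in the main parts, except that the gates of dead tracks are left empty.
\end{enumerate}
Let $\cY$ and $\cN_0$ be the laws of the root's instance when the root has type $1$ and type $0$, respectively.

A descendant $v$ of $u$ is \emph{planted below $u$} if, whenever the path from $u$ to $v$ goes from a node $u'$ to a main child, that child is on track $a_{u'}$. \emph{Planted} alone means planted below the root. All nodes planted below a node of type $1$ have type $1$.

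\begin{theorem}\label{thm:analysis}
The distributions $\cY$ and $\cN_0$ satisfy:
\begin{enumerate}
\item Under $\cY$, the defect is always $0$.
\item Under $\cN_0$, the defect is at least $\gamma_0/2$ with probability at least $1-12D/L$.
\item Every $s$-program has advantage at most $2e^{-L/2}$.
\end{enumerate}
\end{theorem}

Let $\cN$ be $\cN_0$ conditioned on the event in the second assertion. Since $2e^{-L/2}+12D/L\le L^{-1/2}$, the pair $\cY,\cN$ proves Theorem~\ref{thm:main} with $\gamma=\gamma_0/2$.

For the first assertion, note that if $u$ has type $1$, then every child on route $a_u$ has type $1$ and the gate of that route is kept. Induction and Lemma~\ref{lem:join} give $\df(X_u)=0$. The second assertion is a variance calculation, given in Appendix~\ref{app:gap}. The third is the heart of the proof.

\section{The advantage bound of Theorem~\ref{thm:analysis}}\label{sec:analysis}

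For distributions $P,Q$, write $H(P,Q)=\sum_\omega(\sqrt{P(\omega)}-\sqrt{Q(\omega)})^2$, and let $\KL(P\|Q)$ be the relative entropy in nats. We use the standard facts that $H\le\KL$, that total variation distance is at most $\sqrt H$, and that $H$ is convex and does not increase under processing. We also need
\begin{equation}\label{eq:klh}
\KL\bigl(P\,\|\,\eta P+(1-\eta)Q\bigr)\le\bigl(2+\ln(1/\eta)\bigr)H(P,Q),
\end{equation}
whose short proof is in Appendix~\ref{app:kl}.

\subsection{From space to queries}

The following is the randomized simulation theorem of \cite[Section~5]{CFKMP21}, specialized to the inner product gadget, whose discrepancy is $2^{-\Omega(b)}$.

\begin{theorem}[\cite{CFKMP21}]\label{thm:lift}
There is a constant $c\ge1$ such that the following holds for $W\ge2$ and $b\ge c\log W$. Let $\Pi$ be a public-coin two-party protocol with at most $C\le W$ bits of communication, in which the players hold $\bx^1,\ldots,\bx^W$ and $\by^1,\ldots,\by^W$ in $\{0,1\}^b$. There is a randomized decision tree, making at most $c(C/b+1)$ queries, whose output on each $z\in\{0,1\}^W$ is within total variation distance $(C+1)2^{-b/c}$ of the transcript of $\Pi$ on independent uniform pairs $(\bx^i,\by^i)\in\IP^{-1}(z_i)$.
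\end{theorem}

With our choice of $b$, this error is at most $W^{-2}$. A \emph{wide program} is like an $s$-program, but reads $W$ instances of a template simultaneously. At each point it sees all $W$ presence bits.

\begin{lemma}\label{lem:wide}
Let $0\le j\le r$, and consider a wide program on $G^j$ that reads independent encodings of $z_1,\ldots,z_W$. There is a randomized decision tree, making at most $b^{3j}s$ queries to $z$, whose output is within distance $b^{3j}W^{-2}$ of the program's final state for every $z$.
\end{lemma}

\begin{proof}
For $j=0$ the input does not depend on $z$. For $j\ge1$, give the outermost pairs $(\bx^i,\by^i)$ of the $W$ encodings to two players. They process the points $p$ of the outer copy of $G$ in time order, and both know the current state.

By Lemma~\ref{lem:gadget}, one player knows all $W$ outer presence bits of $p$. With these bits and the current state fixed, the part of the program that reads $\{p\}\times G^{j-1}$ is a wide program on fresh encodings of $z$ in $G^{j-1}$. That player runs the decision tree given by induction. To query $z_i$, the player sends $i$ and receives the other half of the $i$th pair, at a cost of at most $2b$ bits. The player then announces the new state.

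The total communication is at most
\[
44b^2\bigl(s+2b\cdot b^{3j-3}s\bigr)\le132\,b^{3j}s\le W.
\]
Theorem~\ref{thm:lift} gives a decision tree with at most $c(132\,b^{3j-1}s+1)\le b^{3j}s$ queries. Its error is at most $44b^2\cdot b^{3j-3}W^{-2}+W^{-2}\le b^{3j}W^{-2}$.
\end{proof}

The \emph{position} of a child is its name with the track number erased. There are $D$ main positions and $2K-1$ side positions: one for each step and one shared by the gates. The \emph{slot} of a leaf is the sequence of $\ell$ positions on its path from the root. Leaves in the same slot have the same value of $\sigma$.

In $T^+$ the positions follow one another in time, and within a position each point of $T$ is replaced by consecutive copies. By induction, the points of a slot form an interval of the time order of $T_\ell$. Within that interval, all copies of one point of $T_0$ come before all copies of the next. Call a leaf \emph{erased} if it is, or lies below, the gate of a dead track. Once the incoming state and the set of erased leaves in a slot are fixed, an $s$-program acts on that slot as a wide program on $T_0$, ignoring any unused coordinates.

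Fix an $s$-program, and apply Lemma~\ref{lem:wide} to each of the $2A$ copies of $G^r$ in each slot. We obtain a randomized query algorithm $\cA$ with the following properties.
\begin{itemize}
\item[(Q1)] It visits the slots in time order. On reaching a slot, it is told which leaves of that slot are erased.
\item[(Q2)] It then queries $z_v$ for at most $2Ab^{3r}s\le e^L$ leaves $v$ of that slot.
\item[(Q3)] For any fixed bits and live tracks, its output is within distance $W\cdot e^{L/2}W^{-2}\le e^{-L}$ of the program's final state.
\end{itemize}
No bound on memory is used in the rest of this section.

\subsection{Many planted leaves are needed}

We first isolate the effect of one round of promotions. Consider an input made of blocks indexed by a finite set $I$. Block $i$ has two possible laws $P_i^0$ and $P_i^1$, and we put $P_i^\eta=\eta P_i^1+(1-\eta)P_i^0$. For $S\subseteq I$, draw the blocks independently, from $P_i^1$ for $i\in S$ and from $P_i^\eta$ for $i\notin S$.

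Fix a deterministic decision tree that queries bits of this input, and let $P_S$ be the law of its transcript. For $i\in S$, let $P_{S,i}$ be the law of the transcript when block $i$ is drawn from $P_i^0$ instead.

\begin{lemma}\label{lem:mask}
Let $S$ be a random subset of $I$, and let $\delta_i=\Pr[i\in S]$. For every $R>1$,
\[
H(\E_SP_S,\ P_\emptyset)\le\bigl(2+\ln(1/\eta)\bigr)\ \E_S\sum_{i\in S}\Bigl(\frac6{\ln R}+8R\delta_i\Bigr)H(P_S,P_{S,i}).
\]
\end{lemma}

\begin{proof}
For fixed $S$, the blocks remain independent given any partial transcript. Suppose that query $t+1$ is made in block $i$. Let $p_t$ and $q_t$ be the conditional laws of its answer under $P_i^1$ and $P_i^\eta$, given the earlier answers in that block. For $i\in S$, the chain rule gives
\[
\kappa_{S,i}:=\KL(P_S\|P_{S\setminus\{i\}})=\E_{P_S}\sum_{t:\ \text{query $t+1$ is in block }i}\KL(p_t\|q_t),
\]
and also $\KL(P_S\|P_\emptyset)=\sum_{i\in S}\kappa_{S,i}$. Since $P_{S\setminus\{i\}}=\eta P_S+(1-\eta)P_{S,i}$, inequality \eqref{eq:klh} reduces the lemma to
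\begin{equation}\label{eq:goal}
H(\E_SP_S,P_\emptyset)\le\E_S\sum_{i\in S}\Bigl(\frac6{\ln R}+8R\delta_i\Bigr)\kappa_{S,i}.
\end{equation}

Below, an unmarked expectation is over $P_\emptyset$. Let $M_S(t)$ be the likelihood ratio of $P_S$ to $P_\emptyset$ after $t$ queries, held constant once the tree halts. This is a martingale starting at $1$. Put
\[
M(t)=\E_SM_S(t),\qquad U(t)=\E_S\min\{M_S(t),R\},
\]
and omit $t$ to denote final values. By concavity, $U(t)$ is a nonnegative supermartingale starting at $1$. Since $U\le M$ and $\E M=1$,
\begin{equation}\label{eq:split}
\begin{split}
H(\E_SP_S,P_\emptyset)=\E(\sqrt M-1)^2&\le2\E(M-U)+2\E(U-1)^2\\
&=6\E(M-U)+2(\E U^2-1).
\end{split}
\end{equation}

For the first term, the function $\phi(x)=x\ln x-x+1$ is convex and nonnegative, with $\phi'(R)=\ln R$. Hence $\max\{x-R,0\}\le\phi(x)/\ln R$, and
\begin{equation}\label{eq:first}
\E(M-U)\le\frac{\E_S\KL(P_S\|P_\emptyset)}{\ln R}=\frac1{\ln R}\,\E_S\sum_{i\in S}\kappa_{S,i}.
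\end{equation}

For the second term, the supermartingale property gives $\E U^2-1\le\sum_t\E(U(t+1)-U(t))^2$. Suppose that query $t+1$ is in block $i$, and let $\lambda$ be the ratio $p_t/q_t$ at its answer. The query multiplies $M_S$ by $\lambda$ if $i\in S$, and leaves it unchanged otherwise. (If $p_t$ is undefined, then $M_S(t)=0$ for all $S\ni i$, and the step contributes nothing.) We have $|\min\{x,R\}-\min\{y,R\}|\le2\sqrt R\,|\sqrt x-\sqrt y|$. So Cauchy--Schwarz over $S$ gives
\[
(U(t+1)-U(t))^2\le4R\delta_i\ \E_S\bigl[\mathbf 1_{i\in S}M_S(t)\bigr]\,(\sqrt\lambda-1)^2.
\]
Given the past, the last factor has expectation $H(p_t,q_t)\le\KL(p_t\|q_t)$. The factor $M_S(t)$ changes the law of the past from $P_\emptyset$ to $P_S$. Summing over $t$,
\begin{equation}\label{eq:second}
\E U^2-1\le4R\ \E_S\sum_{i\in S}\delta_i\kappa_{S,i}.
\end{equation}
Substituting \eqref{eq:first} and \eqref{eq:second} in \eqref{eq:split} proves \eqref{eq:goal}.
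\end{proof}

We now apply this once for every $D$ levels. Condition on the \emph{unordered} pairs $\{a_u,a'_u\}$ at all nodes. Which member of each pair is $a_u$ is still decided by independent fair coins. The transcript of a randomized decision tree is taken to include its random bits.

\begin{lemma}\label{lem:need}
Under this conditioning, let $u$ be a node of height $jD$, and consider a randomized decision tree that queries the bits $z_v$ in the subtree of $u$. Let $Q^\tau$ be the law of its transcript when $u$ has type $\tau$. Then
\[
H(Q^1,Q^0)\le2e^{-8j}\sum_{v\ \mathrm{informative}}2^{D(\sigma(v)-\sigma(u))}\ \Pr\bigl[v\text{ is queried and planted below }u\bigr],
\]
where $v$ ranges over leaves of the subtree and the probability is for $u$ of type $1$.
\end{lemma}

\begin{proof}
We use induction on $j$. Both sides are averages over the random bits, so we may take the tree to be deterministic. For $j=0$, the left side is $0$ unless $u$ is informative and queried, and it is always at most $2$.

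Let $j\ge1$. Let $I$ be the set of nodes $D$ levels below $u$ that are reached without entering a main child on a dead track. Any leaf that is not in the subtree of a node of $I$ descends from such a main child, which has type $1$ regardless of its ancestors. The bits at these leaves are jointly independent of the type of $u$ and of all choices in the rest of the subtree. We fix them and average at the end.

Let $S\subseteq I$ be the set of nodes planted below $u$. If $u$ has type $0$, every node of $I$ is handed $0$. If $u$ has type $1$, exactly the nodes of $S$ are handed $1$. After promotion we are in the setting of Lemma~\ref{lem:mask}: block $i$ consists of the bits in the subtree of $i$, and $Q^1=\E_SP_S$ and $Q^0=P_\emptyset$.

Take $R=2^{D/2}$, and note that $2+\ln(1/\eta)\le5\ln L$. If $\sigma(i)=\sigma(u)$, then $\delta_i=2^{-D}$, and the coefficient of $H(P_S,P_{S,i})$ in Lemma~\ref{lem:mask} is at most $5\ln L\cdot18/D\le e^{-8}$. Otherwise the coefficient is at most $5\ln L\cdot9R\le e^{-8}2^D$. Therefore
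\[
H(Q^1,Q^0)\le e^{-8}\ \E_S\sum_{i\in S}2^{D(\sigma(i)-\sigma(u))}H(P_S,P_{S,i}).
\]
For fixed $S$ and $i\in S$, treat the other blocks as the random bits of a decision tree on block $i$. The induction hypothesis then bounds $H(P_S,P_{S,i})$, with probabilities computed under the same law of the blocks as in $P_S$. A leaf is planted below $u$ exactly when it is planted below some $i\in S$. Summing over $i\in S$ and averaging over $S$ completes the induction.
\end{proof}

\subsection{Few planted leaves are found}

Here we do not condition on the live pairs, and we use the order of the stream.

\begin{lemma}\label{lem:find}
If the root has type $1$, then for every leaf $v$,
\[
\Pr[\cA\text{ queries }v\text{ and }v\text{ is planted}]\le(K-1)^{-(\ell-\sigma(v))}\Pr[\cA\text{ queries }v].
\]
\end{lemma}

\begin{proof}
Let $J$ be the set of the $\ell-\sigma(v)$ ancestors of $v$ at which the path to $v$ enters a main child. Condition on the random bits of $\cA$, on all promotions, on all $a'_u$, and on $a_u$ for $u\notin J$. The remaining variables $a_u$, for $u\in J$, are independent, and each is uniform on $K-1$ tracks.

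If the path uses track $a'_u$ at some $u\in J$, then $v$ is not planted. Suppose it does not. At a node $u$ of type $1$, the main children on track $a'_u$ are handed $0$ and all other children are handed $1$, whatever $a_u$ is. It follows that every node on the path has type $1$, and that no type anywhere in the tree depends on the remaining variables.

For $u\in J$, the variable $a_u$ can therefore affect $\cA$ only through the erasures in the gates of $u$. These gates come after all main children of $u$, and so after the slot of $v$. By (Q1), the conditioning already determines whether $v$ is queried. The conditional probability that $v$ is planted is $(K-1)^{-|J|}$.
\end{proof}

\begin{proof}[Proof of the third assertion of Theorem~\ref{thm:analysis}]
Let $H^*$ be the value of $H$ between the output laws of $\cA$ for the two root types. The live pairs have the same law for both types. Once they are fixed, $\cA$ is a randomized decision tree. Apply Lemma~\ref{lem:need} at the root, average over the live pairs, and then use Lemma~\ref{lem:find} and (Q2):
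\[
H^*\le2e^{-8L}\cdot e^L\sum_{\text{slots with }\sigma\le L/D}2^{D\sigma}(K-1)^{-(\ell-\sigma)}.
\]
For $\sigma\le L/D$ we have $2^{D\sigma}\le(2D^22^D)^{L/D}(2D^2)^{-\sigma}\le e^L(2D^2)^{-\sigma}$. After this substitution, extend the sum to all slots, where it factors over the levels. The sum is at most
\[
e^L\Bigl(\frac D{K-1}+\frac{2K-1}{2D^2}\Bigr)^\ell\le e^L\Bigl(1+\frac5D\Bigr)^{DL}\le e^{6L}.
\]
Thus $H^*\le2e^{-L}$. By (Q3), the program has advantage at most $\sqrt{2e^{-L}}+2e^{-L}\le2e^{-L/2}$.
\end{proof}

\section{Applying hard pairs to LIS and LCS}\label{sec:app}

The next two lemmas apply to any hard pair. The first reduces the advantage at a small cost in the gap. The second enlarges the gap at a large cost in the advantage.

\begin{lemma}\label{lem:square}
Let $d\ge2$ be an integer with $2d^2\beta\le1$. A $(\gamma,s,\beta)$-hard pair of size $m$ yields a $((1-1/d)\gamma,\ s,\ 2d^4\beta^2)$-hard pair of size $d^2m$.
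\end{lemma}

\begin{proof}
Take the skew sum of $d$ \emph{rows}, each a sum of $d$ copies of the template. Give copy $j$ a label $\zeta_j\in\{0,1\}$. Given the labels, fill the copies independently, from $\cY$ for label $1$ and from $\cN$ for label $0$.

In the new yes-distribution, one uniformly chosen row is labeled $1$ throughout and all other labels are $0$. The LIS is $dw$. In the new no-distribution, each row has a single label $1$, in a uniformly chosen place. The LIS is at most $dw-(d-1)\gamma w$. In both cases $\E\zeta_j=1/d$ for every $j$.

Fix an $s$-program. Let $M_j^\tau$ be the stochastic matrix of its change of state across copy $j$ when $\zeta_j=\tau$, and put $\Delta_j=M_j^1-M_j^0$. Measure matrices by the largest $\ell_1$ norm of a row. This norm is submultiplicative and equals $1$ on stochastic matrices. Hardness, applied to each starting state, gives $\|\Delta_j\|\le2\beta$.

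The transition matrix for the whole stream is $\E\prod_j(M_j^0+\zeta_j\Delta_j)$. Expand the product. Terms with at most one factor $\Delta_j$ have the same expectation under the two distributions. In the other terms, the coefficients differ by at most $1$. So the advantage is at most
\[
\frac12\sum_{i\ge2}\binom{d^2}i(2\beta)^i\le\frac12\sum_{i\ge2}\frac{(2d^2\beta)^i}{i!}\le2d^4\beta^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:power}
For $k\ge1$, a $(\gamma,s,\beta)$-hard pair of size $m$ with yes-value $w$ yields a $(1-(1-\gamma)^k,\ s,\ m^k\beta)$-hard pair of size $m^k$ with yes-value $w^k$.
\end{lemma}

\begin{proof}
Use the $k$-fold product of the template $T$. For every sequence $\pi$ of fewer than $k$ points, draw an independent instance $X_\pi\subseteq T$. Include $(p_1,\ldots,p_k)$ if $p_i\in X_{(p_1,\ldots,p_{i-1})}$ for all $i$. If all draws come from $\cY$, the LIS is $w^k$. If all come from $\cN$, it is at most $(1-\gamma)^kw^k$.

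There are at most $m^k$ draws. Switch them from $\cY$ to $\cN$ one at a time. With all other draws fixed, the presence of $p$ in $X_\pi$ affects only the points with prefix $(\pi,p)$. These form an interval in time, and the intervals appear in the time order of $T$. So an $s$-program on the product acts as an $s$-program on $X_\pi$, and each switch costs at most $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lis}]
Set
\[
L=\Bigl\lfloor\frac{\log n}{\log\alpha\cdot(\log\log n)^{5.5}}\Bigr\rfloor,\qquad d=2\lceil\log\log n\rceil+2.
\]
Then $(\log n)^{\delta/2}\le L\le\log n$. Start with the pair of Theorem~\ref{thm:main}, and apply Lemma~\ref{lem:square} $d/2$ times. The quantity $2d^4\beta$ starts below $1/2$ and is squared in each round, so the final advantage is at most $2^{-2^{d/2}}\le n^{-2}$. The gap shrinks by a factor $(1-1/d)^{d/2}\ge1/2$, so it is still $\gamma=\Theta(1/\log^4L)$. The size $m$ has grown by a factor $d^d$, so still $\log m=O(L\log L\log\log L)$.

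Apply Lemma~\ref{lem:power} with $k=\lceil\ln(4\alpha^2)/\gamma\rceil$. Since
\[
k\log m=O(\log\alpha\cdot L\log^5L\log\log L)=o(\log n),
\]
the resulting pair has size at most $n$ and advantage at most $1/n$. Its yes-value is some $V\ge2^k\ge4\alpha^2$, and its no-instances have LIS at most $V/(4\alpha^2)$.

Turn an instance $X$ into a sequence $x$ of length $n$ as follows. If the $i$th point in time exists and belongs to $X$, let $x(i)$ be $n$ plus its index in the value order. Otherwise let $x(i)=n+1-i$. The entries are distinct elements of $[2n]$. Those of the second kind are decreasing, so $\lis(X)\le\lis(x)\le\lis(X)+1$.

A correct estimate is thus at least $V/\alpha$ on yes-instances and at most $V/(2\alpha)$ on no-instances. So an $\alpha$-approximation algorithm has advantage at least $1/3$, and it keeps this advantage for some setting of its random bits. If it used at most $\lfloor e^{L/2}\rfloor$ bits, that setting would give an $s$-program contradicting hardness. Finally, $\lfloor e^{L/2}\rfloor\ge n^{1/(\log\alpha\cdot(\log\log n)^6)}$ for large $n$.
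\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lcs}]
Let $y=(1,2,\ldots,2n)$, and append to $x$ a run of $n$ copies of a symbol outside $y$. The LCS has length $\lis(x)$. Since $y$ is the same for all inputs, access to it can be built into the program.
\end{proof}

\appendix

\section{The gadget of Lemma~\ref{lem:gadget}}\label{app:gadget}

Let $N=4b$. The template has points $P(i,j)$ and $R(i,j)$ of rank $i+j$, for $1\le i\le N$ and $0\le j\le N$. It also has points $Z(j)$ of rank $N+j+1$, for $0\le j<N$. This makes $32b^2+12b\le44b^2$ points.

Time runs through phases $i=1,\ldots,N$. Phase $i$ lists the points $R(i,j)$ by decreasing $j$, and then the points $P(i,j)$ by decreasing $j$. The points $Z(j)$ come last, by increasing $j$. The value order sorts first by $j$, and for equal $j$ it is
\[
P(1,j)<\cdots<P(N,j)<Z(j)<R(N,j)<\cdots<R(1,j).
\]
The relation $\prec$ therefore consists of exactly the following pairs.
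\[
\begin{array}{l|l|l}
\text{pair}&\text{condition}&\text{rank rises by exactly $1$ when}\\\hline
P(i,j)\prec P(i',j')\text{ or }R(i',j')&i<i',\ j\le j'&i'=i+1,\ j'=j\\
R(i,j)\prec P(i',j')&i\le i',\ j<j'&i'=i,\ j'=j+1\\
R(i,j)\prec R(i',j')&i<i',\ j<j'&\text{never}\\
P(i,j)\prec Z(j')&j\le j'&i=N,\ j'=j\\
R(i,j)\prec Z(j')&j<j'&\text{never}\\
Z(j)\prec Z(j')&j<j'&j'=j+1
\end{array}
\]
The rank rises in every case, so we have a ranking of length $2N=8b$.

All points $R$ and $Z$ are present in every instance. A chain of size $2N$ starts at $P(1,0)$ or $R(1,0)$ and raises the rank by $1$ at each step. By the table, such a chain exists if and only if there is a walk $0=j_0,j_1,\ldots,j_N$ with $j_i-j_{i-1}\in\{0,1\}$ such that $P(i,j_i)$ is present for all $i\ge1$.

For $k\in[b]$, we use phases $4k-3,\ldots,4k$ to process $\bx_k$ and $\by_k$. The point $P(i,j)$ is present when $j\bmod3$ is in the set shown.
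\[
\begin{array}{c|cccc}
&i=4k-3&4k-2&4k-1&4k\\\hline
\by_k=1&\{1-\bx_k\}&\{0,2\}&\{0\}&\{0\}\\
\by_k=0&\{1-\bx_k\}&\{1\}&\{2\}&\{0\}
\end{array}
\]
Starting from a multiple of $3$, the walk is forced through these four phases. It stays in place if $\bx_k=\by_k=1$, and otherwise it advances by $3$. Thus $j_N=3(b-\sum_k\bx_k\by_k)$.

Finally, remove $P(N,j)$ unless $j\equiv3(b-1)\pmod6$. The walk survives exactly when $\IP(\bx,\by)=1$. Each phase depends only on $\bx$ or only on $\by$, as required. \qed

\section{The defect bound of Theorem~\ref{thm:analysis}}\label{app:gap}

Define the \emph{score} $\xi(u)\in[0,1]$ of a node as follows. The score of a leaf is its type. The score of an internal node is the larger, over its two live routes, of the weighted average of the scores of the children on the route. A node of type $1$ has score $1$.

Also consider a random descent from $u$ that, at each level, picks a child on some route according to the weights. Let $f(u)$ be the probability of ending at a leaf that is not informative. Every route gives total weight $K/(AD+K)\le1/A$ to side children, so $f(u)$ does not depend on which routes are used. By Markov's inequality,
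\[
f(\mathrm{root})\le\frac{\ell/A}{L/D}=\frac14 .
\]

\begin{claim}\label{clm:score}
Every node satisfies $\df(X_u)\ge\gamma_0(1-\xi(u)-f(u))$.
\end{claim}

\begin{proof}
At a leaf, the right side is positive only if the leaf is informative and has type $0$. Then \eqref{eq:leafgap} applies. At an internal node, the right side is at most $\gamma_0$. A dead route $a$ has an empty gate, so $\df_a(X_u)\ge1/(AD+K)\ge\gamma_0$. For a live route, average the induction hypothesis over the children on it. Lemma~\ref{lem:join} finishes the proof.
\end{proof}

\begin{claim}\label{clm:mean}
If the root has type $0$, its expected score is at most $3D/L$.
\end{claim}

\begin{proof}
Let $\mu_d$ and $V_d$ be the mean and variance of the score of a node of height $d$ that is handed $0$. We count the root as being handed $0$. Then $\mu_0=\eta$ and $V_0\le\eta$.

Consider a node of type $0$ and height $d+1$, and condition on its live tracks. All children on a live route are handed $0$, and their scores are independent. The weights are at most $1/D$. So each of the two route averages has mean $\mu_d$ and variance at most $V_d/D$. Whatever the dependence between the two averages, their maximum has mean at most $\mu_d+\sqrt{V_d/D}$ and variance at most $2V_d/D$. The chance of promotion adds at most $\eta$ to each. Hence
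\[
\mu_{d+1}\le\mu_d+\sqrt{V_d/D}+\eta,\qquad V_{d+1}\le2V_d/D+\eta.
\]
It follows that $V_d\le2\eta$ for all $d$, and $\mu_\ell\le\eta+\ell(\sqrt\eta+\eta)\le3\ell\sqrt\eta=3D/L$.
\end{proof}

By Claim~\ref{clm:mean} and Markov's inequality, the root has score at most $1/4$ with probability at least $1-12D/L$. In that event, Claim~\ref{clm:score} gives defect at least $\gamma_0/2$. \qed

\section{Proof of inequality \eqref{eq:klh}}\label{app:kl}

Let $\phi(x)=x\ln x-x+1$. We first check that, for $u\ge0$,
\[
\phi(u^2)\le\bigl(2+2\ln\max\{u,1\}\bigr)(u-1)^2 .
\]
For $u\le1$, the function $2(u-1)^2-\phi(u^2)$ vanishes at $1$ and has derivative $4(u-1-u\ln u)\le0$, so it is nonnegative. For $u\ge1$, the inequality rearranges to $(4u-2)\ln u\le(3u-1)(u-1)$. This follows from $\ln u\le(u^2-1)/(2u)$ and $(2u-1)(u+1)\le u(3u-1)$.

Now put $\bar P=\eta P+(1-\eta)Q$. Since $P/\bar P\le1/\eta$,
\[
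\KL(P\|\bar P)=\E_{\bar P}\,\phi(P/\bar P)\le\bigl(2+\ln(1/\eta)\bigr)H(P,\bar P).
\]
By convexity, $H(P,\bar P)\le H(P,Q)$. \qed

\end{document}
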